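\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\title[Spontaneous synchronization with Gaussian frequencies]{Spontaneous synchronization in the noisy Kuramoto model with Gaussian frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbc}{\mathbb C}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bbh}{\mathbb H}
\newcommand{\bbe}{\mathbb E}
\newcommand{\bbp}{\mathbb P}
\newcommand{\bbg}{\mathbb G}
\newcommand{\cK}{\mathcal K}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

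\begin{document}
\allowdisplaybreaks
\subjclass{34C15, 35Q84, 60K35, 30C45}
\keywords{Kuramoto model, quenched disorder, synchronization, comparison principle, convex univalent function}

\begin{abstract}
We study the Kuramoto model with white noise and with natural frequencies drawn from a Gaussian law, or from any scale mixture of Gaussian laws. For every positive noise level and every coupling above Sakaguchi's threshold, we prove that $N$ oscillators with uniformly random phases synchronize. The order parameter rises to the value predicted by Sakaguchi at time $(1+o(1))\log N/(2\lambda)$, where $\lambda$ is the linear growth rate, and stays there for a time exponential in $N$. For the kinetic equation, the order parameter tends to zero or to that value for every reflection symmetric initial measure, and for every measure close to one. No smallness of the disorder or closeness to the threshold is required. The proofs rest on a comparison principle for the order parameter, which we derive from the theory of convex conformal maps.
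\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to prove that a noisy population of Kuramoto oscillators with Gaussian frequencies passes from incoherence to synchrony at every supercritical coupling strength. The model \cite{Ku,Sa} is
\begin{equation}\label{particle}
d\theta_j=\Big(\omega_j-\frac KN\sum_{l=1}^N\sin(\theta_j-\theta_l)\Big)dt+\sqrt{2D}\,dW_j,\qquad Z_N:=\frac1N\sum_{j=1}^Ne^{i\theta_j}.
\end{equation}
Here $\theta_j\in\bbt=\bbr/2\pi\mathbb Z$, the $W_j$ are independent Brownian motions, and the frequencies $\omega_j$ are independent with an even law $g$. As $N\to\infty$ one obtains the kinetic equation
\begin{equation}\label{kinetic}
\partial_t\mu+\partial_\theta\Big(\big(\omega+K\Im(Ze^{-i\theta})\big)\mu\Big)=D\,\partial_\theta^2\mu,\qquad Z(t):=\int_{\bbt\times\bbr} e^{i\theta}\,d\mu_t .
\end{equation}
It always has the incoherent solution $\mu_\inc=\frac{d\theta}{2\pi}\otimes g$. For unimodal $g$, the theory of Kuramoto, extended to $D>0$ by Sakaguchi \cite{Sa}, predicts that for
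\begin{equation}\label{Kc}
K>K_c:=2\Big(\int_\bbr\frac{D}{D^2+\omega^2}\,g(d\omega)\Big)^{-1}
\end{equation}
the population leaves this state and $|Z|$ settles at the positive root $R_*$ of a self-consistency equation. That theory only identifies stationary states. Whether the dynamics reaches them is a basic question of the subject; see \cite{St}.

For $D=0$, Carrillo, Choi, Ha, Kang and Kim \cite{CCHKK} proved contraction in a Wasserstein-type distance when $g$ has compact support, the phases start in a half circle and $K$ is large. The half circle condition was removed in \cite{BCM} for identical oscillators and in \cite{HKMP,MP} for large $K$. Local stability of stationary states and the bifurcation at $K_c$ are treated in \cite{Ch,Di,DFG,FGG}. For rational $g$ there is a finite-dimensional reduction \cite{DF,OA}, which white noise destroys.

For $D>0$, the linear instability of $\mu_\inc$ is due to Strogatz and Mirollo \cite{SM}, the local bifurcation to Crawford \cite{Cr}, and the mean-field limit to Dai Pra and den Hollander \cite{DH}. If $g=\delta_0$, then \eqref{kinetic} is a gradient flow and its global dynamics is known \cite{GPP}. The works closest to ours are those of Giacomin, Lu\c con and Poquet \cite{GLP}, who prove local stability of the synchronized states, and of Lu\c con and Poquet \cite{LP}, who follow \eqref{particle} near these states for times of order $\sqrt N$. Both are perturbations of the case $g=\delta_0$, and require the support of $g$ to be small in terms of $K$.

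We assume throughout that $D>0$ and that $g$ is a \emph{Gaussian scale mixture}:
\begin{equation}\label{mixture}
g\ \text{ is the law of }\ \sigma X,\qquad X\sim\mathcal N(0,1),\quad \sigma\ge0\ \text{ independent of }X.
\end{equation}
This covers the Gaussian, Lorentzian, Laplace, logistic, Student and symmetric stable laws, of any width. For $K>K_c$, let $\lambda>0$ be the growth rate of perturbations of $\mu_\inc$, which is given by
\begin{equation}\label{lambda}
\frac K2\int_\bbr\frac{D+\lambda}{(D+\lambda)^2+\omega^2}\,g(d\omega)=1 .
\end{equation}

We prove three results. The first is a comparison principle (Theorem \ref{T-comp}). If a population has been driven by a real field that stays above or below a constant $c\ge0$, then its order parameter lies on the same side of the stationary value for $c$. The second concerns \eqref{kinetic} (Theorem \ref{T-kin}). For every $K$, every measure valued solution invariant under $(\theta,\omega)\mapsto(-\theta,-\omega)$ converges to a stationary state. For $K>K_c$, the alternative $|Z|\to0$ or $|Z|\to R_*$ holds on a weakly open set containing all such data, and every even, unimodal, nonuniform initial law of the phases leads to $R_*$. The third concerns \eqref{particle} with independent uniform initial phases (Theorem \ref{T-part}). For every $K>K_c$ and $\eps\in(0,1)$, with probability tending to one,
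\[
|Z_N(t)|\le\eps\ \text{ for } t\le(1-\eps)\frac{\log N}{2\lambda},\qquad
\big||Z_N(t)|-R_*\big|\le\eps\ \text{ for }(1+\eps)\frac{\log N}{2\lambda}\le t\le e^{\kappa N},
\]
where $\kappa>0$ does not depend on $N$. We do not settle the full conjecture for even unimodal laws. Laws outside \eqref{mixture}, such as the uniform one, are not covered, and neither are kinetic data far from every symmetric measure.

The comparison principle is a property of the average over $g$. The response of a single oscillator to a pulse of the field oscillates in time and has no sign. We continue this response to complex frequencies and express it through the Hadamard product of two conformal maps of the disc, which encode the history before and after the pulse. Without noise these would be the M\"obius maps of \cite{MMS,OA}. We show that with noise they are still convex. A theorem of Ruscheweyh and Sheil-Small then leads to a one-sided bound on the phase of the response, and such a bound makes all Gaussian averages nonnegative.

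Section 2 reduces \eqref{kinetic} to an equation for the field and recalls some facts on convex maps. Section 3 contains the convexity and phase estimates, and Section 4 the comparison principle. The kinetic equation is treated in Section 5 and the particle system in Section 6.

\section{Preliminaries}

Let $\mathcal P_g$ be the set of probability measures on $\bbt\times\bbr$ with second marginal $g$, with the weak topology. We write $d_{BL}$ for the bounded Lipschitz distance. The solution of \eqref{kinetic} with datum $\mu_0\in\mathcal P_g$ is the law $\mu_t$ of $(\theta_t,\omega)$, where $(\theta_0,\omega)$ has law $\mu_0$ and
\begin{equation}\label{one}
d\theta=\big(\omega+\Im(h(t)e^{-i\theta})\big)dt+\sqrt{2D}\,dW,
\end{equation}
with $h=KZ$. The drift is Lipschitz in $(\theta,h)$, uniformly in $\omega$. Hence the solution exists and is unique, and on bounded time intervals $Z$ depends continuously on $\mu_0$; see \cite{Sz}. We call $\mu_0$ \emph{symmetric} if it is invariant under $(\theta,\omega)\mapsto(-\theta,-\omega)$. In that case $Z(t)$ is real.

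\subsection{One oscillator in a prescribed field}
A \emph{field} is a piecewise continuous function $h:\bbr\to\bbc$ with $|h|\le K$. With $z=e^{i\theta}$ and $s=-i\omega$, equation \eqref{one} becomes
\begin{equation}\label{z}
dz=\Big(-(s+D)z+\tfrac12(h-\bar hz^2)\Big)dt+i\sqrt{2D}\,z\,dW .
\end{equation}
We consider \eqref{z} for all $s$ in the closure of $\bbh=\{\Re s>0\}$, and set
\[
\Phi_{\tau,t}(w)=\Phi^h_{\tau,t}(w;s):=\bbe[\,z_t\mid z_\tau=w\,],\qquad \tau\le t.
\]
The process $ze^{-i\sqrt{2D}W}$ solves a Riccati equation, and
\[
\tfrac{d}{dt}|z|^2=-2|z|^2\Re s+(1-|z|^2)\Re(\bar hz).
\]
So the closed unit disc is invariant. Moreover $\Phi_{\tau,t}$ is holomorphic and bounded in a disc $|w|<R$, where $R>1$ and the bound depend only on $K(t-\tau)$. It is holomorphic in $s\in\bbh$ and continuous in $s\in\overline\bbh$. Primes denote derivatives in $w$, and $\vartheta:=w\partial_w$. The backward equation is
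\begin{equation}\label{back}
-\partial_\tau\Phi=L_{h(\tau)}\Phi,\qquad \Phi_{t,t}(w)=w,\qquad L_h:=-s\vartheta-D\vartheta^2+\tfrac12(h-\bar hw^2)\partial_w .
\end{equation}

\begin{lemma}\label{L-memory}
There are $C,\alpha>0$, depending only on $K$ and $D$, such that for every field
\[
|\Phi_{\tau,t}'(w;s)|\le Ce^{-\alpha(t-\tau)},\qquad |w|\le1,\quad s\in\overline\bbh,
\]
and $\Phi_{\tau,t}(e^{i\theta};-i\omega)$ is $C$-Lipschitz in $(\theta,\omega)$. The limits $m_n(t;s)=\lim_{\tau\to-\infty}\bbe[z_t^n\mid z_\tau=w]$ exist uniformly in $|w|\le1$ and $s\in\overline\bbh$, and do not depend on $w$.
\end{lemma}

\begin{proof}
By the maximum principle in $w$ and $s$, we may take $|w|=1$ and $s=-i\omega$. The drift of $\theta_t-\omega t$ and its spatial derivatives are bounded by $K$. Hence, uniformly in $\omega$ and $h$, the transition density over a unit time is bounded below, and the transition operator over a unit time maps bounded functions to Lipschitz functions. By Doeblin's argument the initial phase is forgotten exponentially fast in total variation. This gives the limits $m_n$, and the bound on $\Phi'$ for $t-\tau\ge1$. For $t-\tau\le1$ we have $|\Phi'|\le e^K$. Finally, Duhamel's formula gives $|\partial_\omega\Phi_{\tau,t}|\le\int_\tau^t\sup|\Phi'_{\tau',t}|\,d\tau'$.
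\end{proof}

For $\Psi=\sum\Psi_nw^n$ holomorphic near the closed disc, put $\langle\Psi\rangle_{h,t}=\sum\Psi_nm_n(t;s)$. This is a limit of expectations, so it is bounded by $\sup_{|w|\le1}|\Psi|$. For a bounded continuous function $q$ on $\overline\bbh$ we write
\[
\bbg q:=\int_\bbr q(-i\omega)\,g(d\omega),\qquad\text{and we define}\qquad F[h](t):=\bbg\, m_1(t;\cdot).
\]
Thus $F[h]$ is the order parameter of a population that has been driven by $h$ since $t=-\infty$. The map $F$ commutes with time translations, with multiplication by $e^{i\varphi}$ and, since $g$ is even, with complex conjugation.

\begin{lemma}\label{L-duhamel}
For two fields $h,\tilde h$ and $u=h-\tilde h$, we have
\begin{equation}\label{duhamel}
F[h](t)-F[\tilde h](t)=\int_{-\infty}^t\big(A(t,\tau)u(\tau)-B(t,\tau)\bar u(\tau)\big)\,d\tau,
\end{equation}
where $A=\frac12\bbg\langle(\Phi^h_{\tau,t})'\rangle_{\tilde h,\tau}$ and $B=\frac12\bbg\langle w^2(\Phi^h_{\tau,t})'\rangle_{\tilde h,\tau}$. These kernels are bounded by $Ce^{-\alpha(t-\tau)}$, and are continuous under locally uniform convergence of $h$ and $\tilde h$.
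\end{lemma}

\begin{proof}
The function $\tau\mapsto\langle\Phi^h_{\tau,t}\rangle_{\tilde h,\tau}$ has derivative $\langle(L_{\tilde h}-L_h)\Phi^h_{\tau,t}\rangle_{\tilde h,\tau}$. Its values at $\tau=t$ and $\tau=-\infty$ are the moments $m_1(t;s)$ of $\tilde h$ and of $h$, respectively. The remaining claims follow from Lemma \ref{L-memory} and continuous dependence in \eqref{z}.
\end{proof}

When $h=\tilde h\equiv c\in[0,K]$, we write $F(c)$, $A_c(t-\tau)$ and $B_c(t-\tau)$. In particular,
\[
A_0(\tau)=\tfrac12e^{-D\tau}\hat g(\tau),\qquad B_0=0,\qquad \hat g(\tau)=\bbe\, e^{-\sigma^2\tau^2/2}.
\]
Formulas \eqref{Kc} and \eqref{lambda} read $K_c\int_0^\infty A_0=1$ and $K\int_0^\infty e^{-\lambda\tau}A_0\,d\tau=1$. Sakaguchi's self-consistency equation is $R=F(KR)$.

\subsection{Self-consistent fields}
A field is \emph{self-consistent} if $h=KF[h]$ on $\bbr$. By \eqref{duhamel} and the contraction principle, a solution of this equation on $(-\infty,t_0]$ extends uniquely to $\bbr$. For a solution of \eqref{kinetic}, we put $h=KZ$ on $[0,\infty)$ and $h=0$ on $(-\infty,0)$. Then $Z(t)=\int\Phi_{0,t}(e^{i\theta};-i\omega)\,d\mu_0$, so that
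\begin{equation}\label{approx}
|h(t)-KF[h](t)|\le Ce^{-\alpha t},\qquad t\ge0,
\end{equation}
uniformly in $\mu_0\in\mathcal P_g$.

Since $|m_1|\le1$ and $|\partial_tm_1|\le|\omega|+D+K$, the functions $F[h]$ are uniformly equicontinuous. This gives a compactness property that we use repeatedly: if $h_n-KF[h_n]\to0$ locally uniformly on $\bbr$ or on $(-\infty,0]$, then a subsequence of $h_n$ converges there locally uniformly to a self-consistent field. A \emph{limit field} of $h$ is a locally uniform limit of $h(t_n+\cdot)$ with $t_n\to\infty$. A limit field of a limit field of $h$ is again a limit field of $h$.

\subsection{Convex maps}
Let $\Psi$ be holomorphic near the closed unit disc. We call it \emph{convex} if on the closed disc
\[
\Psi'\ne0\qquad\text{and}\qquad \Re S_\Psi\ge0,\qquad S_\Psi:=1+w\Psi''/\Psi' .
\]
Then $\Psi$ maps the closed disc injectively onto a convex set, whose boundary is analytic and so contains no segment. For $|w|\le1$ we have the classical bounds \cite{Du}
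\begin{equation}\label{classical}
\Big|\frac{\Psi'(w)}{\Psi'(0)}\Big|\ge\frac14,\qquad \Big|\arg\frac{\Psi'(w)}{\Psi'(0)}\Big|\le\pi,\qquad \Big|\frac{\Psi''(0)}{\Psi'(0)}\Big|\le2,\qquad \Re S_\Psi(w)\ge\frac{1-|w|}{1+|w|}.
\end{equation}
The next result was conjectured by P\'olya and Schoenberg \cite{PS}.

\begin{proposition}\label{P-RS}
\emph{\cite{RS}} If $\Psi=\sum\Psi_nw^n$ and $P=\sum P_nw^n$ are convex, then so is their Hadamard product $\Psi\star P=\sum\Psi_nP_nw^n$.
\end{proposition}

For convex $\Psi$, a choice of $\log\Psi'(0)$ determines a continuous logarithm of the divided difference $\Psi[w_1,w_2]$ on the closed bidisc. We define the \emph{chord angle}
\[
\chi(a,b):=\frac{a+b}2+\Im\log\Psi[e^{ia},e^{ib}],\qquad a\le b\le a+2\pi .
\]
It satisfies
\begin{equation}\label{chord}
\Psi(e^{ib})-\Psi(e^{ia})=i\,|\Psi(e^{ib})-\Psi(e^{ia})|\,e^{i\chi(a,b)},\qquad \chi(b-2\pi,a)=\chi(a,b)-\pi .
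\end{equation}
A chord of a convex curve turns forward when either endpoint advances. Hence $\chi$ is nondecreasing in each variable.

\section{Convexity and phase estimates}

In this section we first show that a bound on the phase of a holomorphic function implies positivity of its Gaussian averages. We then prove such bounds for an oscillator in a real field.

\subsection{A criterion for positivity}

\begin{definition}
Let $q$ be holomorphic in $\bbh$ and real on $(0,\infty)$. It is \emph{positive real} if $\Re q\ge0$. It is \emph{lagging} if $q=e^\ell$, where $\ell$ is holomorphic, real on $(0,\infty)$, and $\Im\ell(s)\ge0$ for $\Im s\le0$. We denote by $\cK$ the set of functions $q$ for which $x\mapsto q(\sqrt x)/\sqrt x$ is completely monotone on $(0,\infty)$.
\end{definition}

The set $\cK$ is a convex cone, closed under pointwise limits on $(0,\infty)$. The argument for part (i) below is familiar from the theory of infinitely divisible laws \cite{Bo,SSV}.

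\begin{lemma}\label{L-gauss}
\emph{(i)} If $q_1$ is lagging and $q_2$ is positive real, then $q_1q_2\in\cK$.

\emph{(ii)} If $q\in\cK$ is holomorphic in $\bbh$, and bounded and continuous on $\overline\bbh$, then $\bbg q\ge0$.
\end{lemma}

\begin{proof}
(i) We may assume $q_2\not\equiv0$. Then $q_2$ maps $\bbh$ into itself and the hyperbolic geodesic $(0,\infty)$ into itself. The Schwarz--Pick lemma gives $|\arg q_2(s)|\le|\arg s|$. Therefore
\[
\phi(x)=\log\sqrt x-\log q_1(\sqrt x)-\log q_2(\sqrt x)
\]
is holomorphic in $\bbc\setminus(-\infty,0]$, real on $(0,\infty)$, and has $\Im\phi\ge0$ in the upper half-plane. By Nevanlinna's representation, $\phi'(x)=a+\int_{[0,\infty)}(x+y)^{-2}\nu(dy)$ with $a\ge0$ and $\nu\ge0$. So $\phi'$ is completely monotone, and hence so is $e^{-\phi}$.

(ii) By the Poisson formula,
\begin{equation}\label{poisson}
\frac{q(\sqrt x)}{\sqrt x}=\frac1\pi\int_\bbr\frac{q(-i\omega)}{x+\omega^2}\,d\omega=\int_0^\infty e^{-\beta x}M_q(\beta)\,d\beta,\qquad M_q(\beta):=\frac1\pi\int_\bbr e^{-\beta\omega^2}q(-i\omega)\,d\omega .
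\end{equation}
The function $M_q$ is continuous. Bernstein's theorem and uniqueness of Laplace transforms give $M_q(\beta)\ge0$ for all $\beta>0$. Also $q(0)\ge0$. Now condition on $\sigma$ in \eqref{mixture}.
\end{proof}

\subsection{The backward map}

\begin{lemma}\label{L-future}
Let $h$ be a real field and $\Phi=\Phi^h_{\tau,t}(\cdot\,;s)$. Then $\Phi$ is convex for all $s\in\overline\bbh$. The branch of $\log\Phi'(0)$ that vanishes at $\tau=t$ satisfies
\begin{equation}\label{logbound}
|\log\Phi'(0)|\le(|s|+D+K)(t-\tau).
\end{equation}
If $s=-i\omega$ with $\omega\ge0$, the chord angle of $\Phi$ satisfies $\chi(a,b)\ge0$ whenever $a+b\ge0$.
\end{lemma}

\begin{proof}
A dot denotes $-\partial_\tau$. Put $v=\frac h2(w^{-1}-w)$ and $S=S_\Phi$. As long as $\Phi'\neq0$ on the closed disc, \eqref{back} reads $\dot\Phi=(v-s-DS)\vartheta\Phi$. Since $S=\vartheta\log\vartheta\Phi$ and $\vartheta^2v=v$, we get
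\[
\dot S=-D\vartheta^2S+(v-s-2DS)\vartheta S+S\,\vartheta v+v .
\]
Let $U=\Re S$, and use polar coordinates $w=re^{i\theta}$. On the unit circle we have $v=-ih\sin\theta$, $\vartheta v=-h\cos\theta$ and $\vartheta S=U_r-iU_\theta$. Hence
\[
\dot U=DU_{\theta\theta}+\Im(v-s-2DS)\,U_\theta-(\Re s)\,U_r-(2DU_r+h\cos\theta)\,U .
\]
The function $U$ is harmonic in the disc. At a point where it attains its minimum over the circle, we therefore have $U_\theta=0$, $U_{\theta\theta}\ge0$ and $U_r\le0$. Thus $\dot U\ge-M|U|$ at that point, with $M$ locally bounded in time. Since $U=1$ initially, $U$ stays nonnegative. Next,
\[
\dot\Phi'(0)=-(s+D)\Phi'(0)+\tfrac h2\Phi''(0).
\]
With \eqref{classical}, this gives \eqref{logbound} and a positive lower bound for $|\Phi'|$ on the closed disc. So $\Phi'$ never vanishes there, and $\Phi$ is convex for all $\tau\le t$.

Now let $s=-i\omega$ with $\omega\ge0$. By monotonicity of $\chi$, it suffices to prove that
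\[
\Lambda(b):=\chi(-b,b)=\Im\log\Phi[e^{-ib},e^{ib}]\ge0,\qquad 0\le b\le\pi .
\]
The last expression extends $\Lambda$ to a smooth, even, $2\pi$-periodic function. Write
\[
\Delta(b)=\Phi(e^{ib})-\Phi(e^{-ib})=i\rho(b)e^{i\Lambda(b)},\qquad \rho(b)=2\sin b\,\big|\Phi[e^{-ib},e^{ib}]\big| .
\]
On the circle $\dot\Phi=D\Phi_{\theta\theta}+(\omega-h\sin\theta)\Phi_\theta$, so that
\[
\dot\Delta=D\Delta_{bb}-h\sin b\,\Delta_b+\omega\big(\Phi_\theta(e^{ib})-\Phi_\theta(e^{-ib})\big).
\]
Dividing by $\Delta$ and taking imaginary parts, we find for $0<b<\pi$
\[
\dot\Lambda=D\Lambda_{bb}+\Big(2D\frac{\rho_b}{\rho}-h\sin b\Big)\Lambda_b+\omega\,(\partial_1\chi+\partial_2\chi)(-b,b).
\]
The last term is nonnegative because $\Phi$ is convex. As $b\to0$ or $b\to\pi$, the product $\rho_b\Lambda_b/\rho$ tends to $\Lambda_{bb}$. Hence $\dot\Lambda\ge0$ at every minimum point of $\Lambda$, including the endpoints. Since $\Lambda=0$ initially, we conclude that $\Lambda\ge0$.
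\end{proof}

\subsection{The stationary state}
Fix $c\in(0,K]$. Let $m_n(s)$ be the moments for the constant field $c$, and put
\[
P_c(w;s):=\sum_{n\ge1}m_n(s)w^n .
\]
To any $P=\sum_{n\ge1}P_nw^n$ we associate $f_P(\theta)=\frac1\pi\Re P(e^{-i\theta})$, so that $\int_\bbt f_Pe^{in\theta}d\theta=P_n$ for $n\geq 1$. We say that $P$ is \emph{skewed} if $f_P(\theta)\ge f_P(-\theta)$ for $0<\theta<\pi$.

\begin{lemma}\label{L-past}
\emph{(i)} We have $\Re m_1>0$ on $\overline\bbh$, $m_1(s)\sim c/(2s)$ as $s\to\infty$, and $m_{n+1}(s)=m_1(s)\,m_n(s+D)$.

\emph{(ii)} The function $P_c(\cdot\,;s)$ is entire and convex for every $s\in\overline\bbh$.

\emph{(iii)} It is skewed if $\Im s\le0$.
\end{lemma}

\begin{proof}
(i) Stationarity gives $m_0=1$, $|m_n|\le1$ and
\begin{equation}\label{rec}
(s+Dn)m_n=\tfrac c2(m_{n-1}-m_{n+1}),\qquad n\ge1.
\end{equation}
Any bounded solution of \eqref{rec} satisfies $\sup_{k\ge n}|m_k|\le\frac c{Dn}\sup_{k\ge n-1}|m_k|$, so it decays faster than any exponential. Multiplying by $\bar m_n$ and summing, we obtain
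\[
\sum_{k\ge n}(\Re s+Dk)|m_k|^2=\tfrac c2\Re(m_{n-1}\bar m_n),\qquad n\ge1.
\]
Thus a bounded solution with one vanishing term is zero, and a bounded solution is determined by $m_0$. The latter fact gives $m_{n+1}(s)=m_1(s)m_n(s+D)$. The identity also shows that $y_n=m_n/m_{n-1}$ has positive real part. By \eqref{rec},
\[
y_n=\frac{c}{2(s+Dn)+cy_{n+1}},\qquad\text{hence}\qquad |y_n|\le\frac c{2Dn},\qquad y_n\sim\frac c{2s}\quad(s\to\infty).
\]

(ii) First let $s=-i\omega$ and $p(\theta)=P_c(e^{i\theta};s)$. Summing \eqref{rec} against $e^{in\theta}$ gives
\[
Dp_\theta+(\omega+c\sin\theta)p=\tfrac{ic}2(e^{i\theta}+m_1).
\]
Let $u=\Re(e^{i\gamma}p)-l$, with $\gamma$ and $l$ real. Then $u\not\equiv0$, and $T=Du_\theta+(\omega+c\sin\theta)u$ is a trigonometric polynomial of degree at most one. If $T\equiv0$, then $u$ has no zeros. Otherwise, Rolle's theorem for $e^{(\omega\theta-c\cos\theta)/D}u$ shows that $u$ has no more zeros per period than $T$, counted with multiplicity. So every line meets the closed curve $p$ at most twice, with multiplicity.

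It follows that $p_\theta$ and $p_{\theta\theta}$ are everywhere linearly independent over $\bbr$. The curve is also simple, since a tangent at a double point would meet it three times. By the argument principle $P_c$ is univalent and the curve is positively oriented. Its curvature is therefore positive, and $P_c$ is convex.

For general $s$ we use continuity in $c$. The function
\[
\tilde P=P_c/m_1=w+y_2w^2+y_2y_3w^3+\cdots
\]
and its $w$-derivatives are continuous on the compact set where $|w|\le1$, $s\in\overline\bbh\cup\{\infty\}$ and $0\le c\le K$. Here $\tilde P=w$ if $c=0$ or $s=\infty$. Let $I$ be the set of $c$ for which $\tilde P'\ne0$ for all such $(w,s)$. It is open and contains $0$. For $c\in I$, the function $\Re S_{\tilde P}(w)$ is bounded and harmonic in $s\in\bbh$, and nonnegative on the imaginary axis. Hence $\tilde P$ is convex for every $s$, and $|\tilde P'|\ge\frac14$ by \eqref{classical}. So $I$ is closed, and $I=[0,K]$.

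(iii) For $s=-i\omega$ with $\omega>0$, the function $f_{P_c}+\frac1{2\pi}$ is the stationary density of \eqref{one}. It is a positive multiple of $e^{c\cos\theta/D}\int_0^\infty e^{-(\omega y+c\cos(y+\theta))/D}dy$. So $f_{P_c}(\theta)-f_{P_c}(-\theta)$ has the sign of
\[
\int_0^\infty e^{-\omega y/D}\big(e^{-c\cos(y+\theta)/D}-e^{-c\cos(y-\theta)/D}\big)\,dy .
\]
For $0<\theta<\pi$, the bracket is odd and $2\pi$-periodic in $y$, and positive on $(0,\pi)$. The weight decreases, so the integral is positive. Finally, $f_{P_c}(\theta)-f_{P_c}(-\theta)$ is a bounded harmonic function of $s$ in the quadrant $\{\Re s>0>\Im s\}$, and it vanishes for real $s$. The maximum principle completes the proof.
\end{proof}

\subsection{The Hadamard product}
The next lemma joins the two parts of the history.

\begin{lemma}\label{L-product}
Let $h$ be a real field and $\Phi=\Phi^h_{\tau,t}$. Let $P$ be $P_c(\cdot\,;s)$, or $P_c(\cdot\,;s+D)$, or a fixed convex function with real coefficients, $P(0)=0$ and $P'(0)>0$. Put $Q=\Phi\star P$. Then, as functions of $s$, $Q'(1)$ is lagging and $S_Q(1)$ is positive real.
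\end{lemma}

\begin{proof}
By Lemmas \ref{L-future} and \ref{L-past} and Proposition \ref{P-RS}, $Q$ is convex for every $s\in\overline\bbh$. It has real coefficients for real $s$, so $S_Q(1)$ is positive real. Define
\[
\ell(s)=\log\Phi'(0)+\log P'(0)+\log\frac{Q'(1)}{Q'(0)} ,
\]
using the principal branch in the second term and continuation from $w=0$ in the third. This logarithm of $Q'(1)$ is holomorphic in $\bbh$, continuous on $\overline\bbh$ and real on $[0,\infty)$. By \eqref{classical} and \eqref{logbound}, $|\Im\ell(s)|\le C(1+|s|)$. By the Phragm\'en--Lindel\"of principle in a quadrant, it suffices to prove that $\Im\ell(-i\omega)\ge0$ for $\omega\ge0$.

Let $s=-i\omega$ and $f=f_P$. Since $P$ is convex, $f$ has a single maximum point $\theta_+$ and a single minimum point $\theta_-$ on $\bbt$, and is strictly monotone between them. Since $P$ is skewed, we may take $\theta_+\in[0,\pi]$ and $\theta_-\in(\theta_+,\theta_++2\pi)$. Both points depend continuously on $\omega$, and $(\theta_+,\theta_-)=(0,\pi)$ for $\omega=0$. For $\min f<l<\max f$, the set $\{f\ge l\}$ is an arc $[a_l,b_l]$ with
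\[
\theta_--2\pi<a_l<\theta_+<b_l<\theta_- .
\]
Moreover $a_l+b_l\ge0$. Indeed, if the arc contains $[-\theta,0]$ with $\theta\le\pi$, then by skewness it contains $[0,\theta]$; and it is not the whole circle.

Let $\chi$ be the chord angle of $\Phi$, and put $\chi_*=\chi(\theta_+,\theta_-)$. Monotonicity of $\chi$, \eqref{chord} and Lemma \ref{L-future} give
\begin{equation}\label{sector}
\max(0,\chi_*-\pi)\le\chi(a_l,b_l)\le\chi_* .
\end{equation}
Decomposing $f$ into its level sets, we find
\[
Q'(1)=\frac1i\int_\bbt f(\theta)\,\partial_\theta\Phi(e^{i\theta})\,d\theta=\int_{\min f}^{\max f}\big|\Phi(e^{ib_l})-\Phi(e^{ia_l})\big|\,e^{i\chi(a_l,b_l)}\,dl .
\]
The sector \eqref{sector} has opening at most $\pi$, and $Q'(1)\ne0$. So $Q'(1)$ has a unique argument in $[\chi_*-\pi,\chi_*]$, and this argument is nonnegative. It is continuous in $\omega$. For $\omega=0$ we have $\chi_*=\pi/2$ and $Q'(1)>0$, so it vanishes there. It therefore equals $\Im\ell(-i\omega)$ for all $\omega\ge0$.
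\end{proof}

\begin{remark}\label{R-x}
For real $h$ and $-1<x<1$, the function $s\mapsto\Phi'(x;s)$ is lagging. For $x>0$, take $P=xw/(1-xw)$, so that $Q'(1)=x\Phi'(x)$. For $x<0$, use $\Phi^{-h}(w)=-\Phi^h(-w)$. The case $x=0$ follows by continuity.
\end{remark}

\section{A comparison principle for the order parameter}

We call $t$ a \emph{record time} of a real field $h$ if $\int_\tau^th\ge0$ for all $\tau\le t$.

\begin{theorem}\label{T-comp}
Suppose that $g$ satisfies \eqref{mixture}, and let $h$ be a real field.

\emph{(i)} If $\tilde h\equiv c\in[0,K]$, the kernels in \eqref{duhamel} satisfy $A\ge B\ge0$. In particular, $F[h](t)\ge F(c)$ if $h\ge c$ on $(-\infty,t]$, and $F[h](t)\le F(c)$ if $h\le c$ on $(-\infty,t]$.

\emph{(ii)} There is $\tau_0>0$, independent of $h$, with the following property. If $t$ is a record time, then $F[h](t)\ge0$, with equality only if $h=0$ almost everywhere on $[t-\tau_0,t]$.
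\end{theorem}

\begin{proof}
(i) Write $\Phi=\Phi^h_{\tau,t}=\sum\Phi_nw^n$, and $\langle\cdot\rangle$ for the stationary average in the field $c$. For $c=0$ we have $B=0$ and $A=\frac12\bbg\Phi'(0)\ge0$, by Remark \ref{R-x} and Lemma \ref{L-gauss}. For $c>0$, put $Q=\Phi\star P_c$. Since $\langle L_c\Phi\rangle=0$,
\[
\tfrac c2\langle(1-w^2)\Phi'\rangle=\langle s\vartheta\Phi+D\vartheta^2\Phi\rangle=Q'(1)\big(s+DS_Q(1)\big).
\]
By Lemma \ref{L-past}(i),
\[
\langle w^2\Phi'\rangle=\sum_{n\ge1}n\Phi_nm_{n+1}=\big(\Phi\star P_c(\cdot\,;s+D)\big)'(1)\;m_1(s).
\]
By Lemma \ref{L-product}, each right-hand side is a lagging function times a positive real one. Each left-hand side is bounded on $\overline\bbh$. Lemma \ref{L-gauss} gives $A-B\ge0$ and $B\ge0$.

(ii) Let $x(\tau)=-\tanh\big(\frac12\int_\tau^th\big)\in(-1,0]$, so that $\partial_\tau x=\frac h2(1-x^2)$. By \eqref{back},
\[
\frac d{d\tau}\Phi_{\tau,t}(x(\tau))=x\,\Phi'(x)\big(s+DS_\Phi(x)\big).
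\]
The function being differentiated vanishes at $\tau=t$, and tends to the moment $m_1(t;s)$ of $h$ as $\tau\to-\infty$. Hence
\[
m_1(t;s)=\int_{-\infty}^t|x|\,\Phi'(x)\big(s+DS_\Phi(x)\big)\,d\tau .
\]
By Remark \ref{R-x} and Lemma \ref{L-future}, the integrand is a lagging function times a positive real one.

Choose $\tau_0$ so that $|x(\tau)|\le\frac13$ and $\bbg\Phi'_{\tau,t}(x(\tau))\ge\frac12$ for $t-\tau\le\tau_0$. This is possible uniformly in $h$, since $\Phi'$ is bounded and tends to $1$ as $\tau\to t$, locally uniformly in $\omega$. For these $\tau$, the function $s+DS_\Phi(x)-D/2$ is still positive real, by \eqref{classical}. So the bounded function
\[
m_1(t;s)-\frac D2\int_{t-\tau_0}^t|x|\,\Phi'(x)\,d\tau
\]
belongs to $\cK$. Lemma \ref{L-gauss} gives $F[h](t)\ge\frac D4\int_{t-\tau_0}^t|x|\,d\tau$, which proves the claim.
\end{proof}

The sign of $B$ also identifies the stationary states.

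\begin{proposition}\label{P-stat}
The ratio $F(c)/c$ is strictly decreasing on $(0,K]$ and tends to $1/K_c$ as $c\to0$. If $K>K_c$, the equation $c=KF(c)$ has exactly one positive root $c_*=KR_*$, and
\begin{equation}\label{mass}
K\int_0^\infty(A_{c_*}-B_{c_*})<1=K\int_0^\infty(A_{c_*}+B_{c_*}).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{duhamel}, $\frac{dF}{dc}=\int(A_c-B_c)$. Differentiating $F[ce^{i\varphi}]=e^{i\varphi}F(c)$ at $\varphi=0$ gives $F(c)/c=\int(A_c+B_c)$. Also $F(K)<1$. Since $B_c$ is continuous and nonnegative, everything follows if we show that $2B_c(0)=\bbg m_2>0$ for $c>0$.

We have $m_2=m_1y$, where $y(s)=m_1(s+D)$ has positive real part on $\overline\bbh$. By \eqref{poisson}, $y(\sqrt x)/\sqrt x$ is the Laplace transform of a continuous function $M_y>0$. The function $m_1$ is lagging, by Lemma \ref{L-past}(i) and (iii). Lemma \ref{L-gauss}(i), with $q_2=s$, shows that $m_1(\sqrt x)$ is the Laplace transform of a positive measure $\nu$. Since $m_1(\sqrt x)\sim c/(2\sqrt x)$, this measure charges every neighborhood of $0$. Now $M_{m_2}=\nu*M_y$ almost everywhere, and the right-hand side is bounded away from zero on compact subsets of $(0,\infty)$. So $M_{m_2}>0$ everywhere. As $m_2(0)>0$ too, we get $\bbg m_2>0$.
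\end{proof}

We denote by $\mu_*\in\mathcal P_g$ the stationary law of $(\theta,\omega)$ in the field $c_*$. It is Sakaguchi's synchronized state.

\section{Asymptotic synchronization for the kinetic equation}

In the lemmas of this section we assume $K>K_c$. We first study self-consistent fields, and then pass to solutions of \eqref{kinetic} through \eqref{approx}. For $k\in L^1(0,\infty)$, we write $k*u(t)=\int_0^\infty k(\tau)u(t-\tau)\,d\tau$, and $\mathcal Lk$ for the Laplace transform. We use the Paley--Wiener theorem \cite[Chapter 2]{GLS} in this form: if $1+\mathcal Lk(p)\ne0$ for $\Re p\ge0$, then $u\mapsto u+k*u$ has an inverse $u\mapsto u+r*u$ with $r\in L^1(0,\infty)$.

\subsection{Real fields}
Choose $T_0$ with $K\int_0^{T_0}A_0>1$. By Theorem \ref{T-comp}(i) with $c=0$ and continuity of the kernel, there are $\delta_1>0$ and $q_0>1$ such that every field $h\ge0$ satisfies
\begin{equation}\label{persist}
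KF[h](t)\ge q_0\inf_{[t-T_0,t]}h\qquad\text{whenever}\qquad \sup_{[t-T_0,t]}h\le\delta_1 .
\end{equation}

\begin{lemma}\label{L-real}
Let $h\not\equiv0$ be real and self-consistent.

\emph{(i)} If $t$ is a record time, then $h>0$ on $[t,\infty)$.

\emph{(ii)} If $h\ge0$ on $\bbr$, then $h(t)\to c_*$ as $t\to\infty$.
\end{lemma}

\begin{proof}
(i) By Theorem \ref{T-comp}(ii), $h(t)\ge0$. If $h(t)=0$, then $h=0$ on $[t-\tau_0,t]$, and $t-\tau_0$ is another record time at which $h$ vanishes. By induction $h=0$ on $(-\infty,t]$, hence on $\bbr$. So $h(t)>0$. A first zero after $t$ would be a record time, so there is none.

(ii) Every time is a record time, so $h>0$. Suppose that $\liminf_{t\to\infty}h=0$. Choose $t_n\to\infty$ with $h(t_n)=\min_{[0,t_n]}h\to0$. Every limit of $h(t_n+\cdot)$ is nonnegative, self-consistent and vanishes at $0$, so it is zero by (i). For large $n$, \eqref{persist} then gives $h(t_n)\ge q_0h(t_n)$, which is impossible.

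Thus any limit field of $h$ has a positive infimum $c_-$. Let $c_+$ be its supremum. Theorem \ref{T-comp}(i) gives $c_-\ge KF(c_-)$ and $c_+\le KF(c_+)$. By Proposition \ref{P-stat}, $c_+\le c_*\le c_-$.
\end{proof}

\subsection{Complex fields near the stationary states}
The kernel $A_0$ is positive and strictly decreasing. Hence $\Im\mathcal LA_0(p)\ne0$ if $\Re p\ge0$ and $\Im p\neq0$. So $\lambda$ is the only zero of $1-K\mathcal LA_0$ in $\Re p\ge0$, and it is simple. The quotient $(1-K\mathcal LA_0(p))/(p-\lambda)$ is the transform of the integrable function $K\int_\tau^\infty e^{-\lambda(y-\tau)}A_0(y)\,dy$. We may therefore apply the Paley--Wiener theorem to
\[
\frac{p+1}{p-\lambda}\,\big(1-K\mathcal LA_0(p)\big).
\]
It yields $r\in L^1(0,\infty)$ with $(1+\mathcal Lr)(1-K\mathcal LA_0)=1-\frac{1+\lambda}{p+1}$. For a bounded function $u$, put
\[
E=u-KA_0*u,\qquad \tilde E=E+r*E,\qquad X(t)=\int_{-\infty}^te^{-(t-\tau)}u(\tau)\,d\tau .
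\]
Then
\begin{equation}\label{normal}
u=(1+\lambda)X+\tilde E,\qquad \frac{dX}{dt}=\lambda X+\tilde E .
\end{equation}
To measure the distance from the synchronized states, we use
\[
d_h(t):=\min_{|\zeta|=c_*}\ \sup_{[t-1,t]}|h-\zeta| .
\]

\begin{lemma}\label{L-local}
There is $\delta_0\in(0,c_*)$ such that the following hold for every self-consistent field $h$.

\emph{(i)} If $h\not\equiv0$ and $|h|\le\delta_0$ on $(-\infty,0]$, then $h(t)\to c_*e^{i\varphi}$ as $t\to\infty$, for some $\varphi\in\bbr$.

\emph{(ii)} If $d_h\le\delta_0$ on $(-\infty,0]$, then $h$ is a constant of modulus $c_*$.
\end{lemma}

\begin{proof}
In this proof, $o(\cdot)$ refers to $\delta_0\to0$, uniformly in the fields and in time.

(i) Suppose that two self-consistent fields are bounded by $\delta_0$ on $(-\infty,t_0]$ and agree at $t_0$. Let $u$ be their difference, and let $\|\cdot\|$ be the supremum norm on $(-\infty,t_0]$. Lemma \ref{L-duhamel} gives $\|E\|=o(1)\|u\|$. The first equation in \eqref{normal} gives $|X(t_0)|\le C\|E\|$. Solving the second backward in time, we get $\|X\|\le C\|E\|$, and then $\|u\|\le C\|E\|$. So $u=0$ if $\delta_0$ is small.

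Comparing $h$ with $0$, we see that $h$ has no zero in $(-\infty,0]$. After a rotation, $h(0)>0$. Comparing $h$ with $\bar h$, we see that $h$ is real, hence positive on $(-\infty,0]$. Lemma \ref{L-real} now shows that $h>0$ on $\bbr$ and that $h\to c_*$.

(ii) Write $h=(c_*+\rho)e^{i\varphi}$ on $(-\infty,0]$, with $\rho$ and $\varphi$ real and continuous. Put
\[
\eta=\sup_{t\le0}|\rho(t)|+\sup_{t\le0,\ 0\le y\le1}|\varphi(t)-\varphi(t-y)|\le C\delta_0 .
\]
For fixed $t\le0$, apply \eqref{duhamel} to the fields $e^{-i\varphi(t)}h$ and $c_*$. Their difference at time $\tau\le t$ is
\[
\rho(\tau)+ic_*\big(\varphi(\tau)-\varphi(t)\big)+O\big(\eta^2(1+t-\tau)^2\big).
\]
Let $k_\pm=K(A_{c_*}\pm B_{c_*})$. Both kernels are nonnegative, by Theorem \ref{T-comp}(i). Taking real and imaginary parts, we obtain
\[
\rho-k_-*\rho=o(\eta),\qquad \varphi-k_+*\varphi=o(\eta).
\]
By \eqref{mass}, the first equation gives $\sup|\rho|=o(\eta)$.

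Let $k(\tau)=\int_\tau^\infty k_+$. Since $k(0)=1$, we have $\frac d{dt}(k*\varphi)=\varphi-k_+*\varphi$. For $0\le y\le1$, the bounded function $\psi=\varphi-\varphi(\cdot-y)$ therefore satisfies both $k*\psi=o(\eta)$ and $\psi-k_+*\psi=o(\eta)$. The sum of these two equations has symbol
\[
1-\mathcal Lk_++\mathcal Lk=(1+p)\,\mathcal Lk(p),\qquad \mathcal Lk(p)=\frac{1-\mathcal Lk_+(p)}p .
\]
Because $k_+$ is a probability density, this symbol has no zero in $\Re p\ge0$. The Paley--Wiener theorem gives $\psi=o(\eta)$. Thus $\eta=o(\eta)$, and $\eta=0$ if $\delta_0$ is small.
\end{proof}

Both statements survive small errors in the equation $h=KF[h]$. In the next lemma, fields are continuous on the intervals concerned.

\begin{lemma}\label{L-robust}
\emph{(i)} For $0<\eps\le\delta_0$ there are $\eta,L>0$ with the following property. If $|h-KF[h]|\le\eta$ on $[t_0-L,t_1]$ and $d_h<\eps$ on $[t_0-L,t_0]$, then $d_h<\eps$ on $[t_0,t_1]$.

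\emph{(ii)} For $0<\delta\le\delta_0$ and $\eps,L>0$ there are $\eta',L'>0$ with the following property. Suppose that $|h-KF[h]|\le\eta'$ on $[t_0-L',t_0+L']$, that $|h|\le\delta$ on $[t_0-L',t_0]$, and that $|h(t_0)|=\delta$. Then $d_h<\eps$ on some subinterval of $[t_0,t_0+L']$ of length $L$.
\end{lemma}

\begin{proof}
If (i) fails, take counterexamples with $\eta\to0$ and $L\to\infty$. Translate each one so that the first time after $t_0$ at which $d_h=\eps$ becomes $0$. A subsequence converges on $(-\infty,0]$ to a self-consistent field with $d_h\le\eps$ there and $d_h(0)=\eps$. This contradicts Lemma \ref{L-local}(ii).

If (ii) fails, take counterexamples with $t_0=0$, $\eta'\to0$ and $L'\to\infty$. A subsequence converges on $\bbr$ to a field as in Lemma \ref{L-local}(i). For this field $d_h(t)\to0$, which is a contradiction.
\end{proof}

\subsection{Convergence of measure valued solutions}

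\begin{theorem}\label{T-kin}
Suppose that $D>0$ and that $g$ satisfies \eqref{mixture}. Let $\mu_t$ be the solution of \eqref{kinetic} with datum $\mu_0\in\mathcal P_g$.
\begin{enumerate}
\item[(i)] If $K\le K_c$ and $\mu_0$ is symmetric, then $\mu_t\to\mu_\inc$ in total variation.
\item[(ii)] If $K>K_c$ and $\mu_0$ is symmetric, then $\mu_t$ converges in total variation to $\mu_\inc$, to $\mu_*$, or to the rotation of $\mu_*$ by $\pi$.
\item[(iii)] If $K>K_c$, the set of $\mu_0$ for which $|Z(t)|\to0$ or $|Z(t)|\to R_*$ is open in $\mathcal P_g$.
\item[(iv)] Let $K>K_c$ and $\mu_0=\varrho\otimes g$, where $\varrho$ is an even, unimodal, nonuniform probability measure on $[-\pi,\pi]$. Then $\mu_t\to\mu_*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $h=KZ$ as in \eqref{approx}, so that all its limit fields are self-consistent. If $h$ converges to a constant, then $\mu_t$ converges in total variation to the corresponding stationary law. Indeed, on $[t-T,t]$ we may replace $h$ by its limit using Girsanov's theorem, and then apply the Doeblin estimate. Both steps are uniform in $\omega$. So it suffices to study $h$.

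(i) Let $c$ be the supremum of the modulus of a limit field. Theorem \ref{T-comp}(i), applied to this field and its negative, gives $c\le KF(c)$. By Proposition \ref{P-stat}, $c=0$.

(iii) We prove slightly more. Suppose only that $h$ has a limit field which is $0$ or a constant of modulus $c_*$. We claim that the alternative in (iii) holds for $\mu_0$ and for all nearby data.

Take the constants of Lemma \ref{L-robust} for $\eps=\delta=\delta_0$. There is an interval $J$ of length $L+L'$ on which $\sup|h|<\delta_0$ or $\sup d_h<\delta_0$. We may take it so late that the error \eqref{approx} is at most $\min(\eta,\eta')$ from the start of $J$ on. The same holds for nearby data, by continuous dependence. By Lemma \ref{L-robust}, each of these solutions satisfies either $|h|<\delta_0$ for all large $t$, or $d_h<\delta_0$ for all large $t$. In the first case all its limit fields vanish, by Lemma \ref{L-local}(i) and $\delta_0<c_*$. In the second case they are constants of modulus $c_*$, by Lemma \ref{L-local}(ii). This proves the claim.

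(ii) Here $h$ is real. Let $H(t)=\int_0^th$. After a rotation by $\pi$ if necessary, $\limsup_{t\to\infty} H>-\infty$. If this upper limit is infinite, choose $t_n\to\infty$ with $H(t_n)=\max_{[0,t_n]}H$. If it is finite, choose $t_n\to\infty$ along which it is attained. In both cases $0$ is a record time for any limit $h^\circ$ of $h(t_n+\cdot)$.

By Lemma \ref{L-real}(i), the limit fields of $h^\circ$ are nonnegative. By Lemma \ref{L-real}(ii), each of them is zero or tends to $c_*$. So $0$ or $c_*$ is a limit field of $h$. The claim above shows that $|h|\to0$ or $|h|\to c_*$. Since $h$ is real and continuous, it converges.

(iv) The measure $\varrho$ is a mixture of uniform laws on arcs $[-\beta,\beta]$, $0\le\beta\le\pi$. The Fourier coefficients of such a law are $\varrho_n=\sin(n\beta)/(n\beta)$, read as $1$ if $\beta=0$. For $\beta<\pi$, the series $\sum_{n\ge1}\varrho_nw^n$ maps the disc conformally onto a strip or a half-plane. Hence $P^y=\sum_{n\ge1}\varrho_n(yw)^n$ is admissible in Lemma \ref{L-product} for $0<y<1$. With $\Phi=\Phi_{0,t}$, the mean of $\Phi-\Phi(0)$ over the arc is
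\[
\sum_{n\ge1}\varrho_n\Phi_n=\int_0^1(\Phi\star P^y)'(1)\,\frac{dy}y\in\cK .
\]
For $\beta=\pi$ this mean is zero. By Lemma \ref{L-gauss}, $Z(t)\ge\bbg\Phi_{0,t}(0)=F[h](t)$, that is, $h\ge KF[h]$ on $[0,\infty)$.

We have $h(0)>0$. A first positive zero of $h$ would be a record time with $F[h]\le0$, contrary to Theorem \ref{T-comp}(ii). So $h>0$ on $[0,\infty)$. If $h$ tended to $0$, then \eqref{persist} would fail at late times $t$ with $h(t)=\min_{[0,t]}h$. By (ii), $h\to c_*$.
\end{proof}

\section{Spontaneous synchronization of the particle system}

In this section $K>K_c$, and the pairs $(\theta_j(0),\omega_j)$ in \eqref{particle} are independent with law $\mu_\inc$, and independent of the noise. We put $h_N=KZ_N$ for $t\ge0$ and $h_N=0$ for $t<0$. Each $\theta_j$ solves \eqref{one} in this random complex field.

\subsection{Approximate self-consistency}

\begin{lemma}\label{L-error}
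For every $\eta>0$ there is $\kappa>0$ such that
\[
\lim_{N\to\infty}\bbp\Big(\sup_{0\le t\le e^{\kappa N}}|h_N-KF[h_N]|\le\eta\Big)=1.
\]
In particular, $\sup_{[0,T]}|h_N|\to0$ in probability for every fixed $T$.
\end{lemma}

\begin{proof}
Let $\mu_0^N$ be the initial empirical measure and $g_N$ its frequency marginal. Choose $\eps_N\to0$ so that the event $d_{BL}(\mu_0^N,\mu_\inc)\le\eps_N$ has probability tending to one, and work on this event. Fix $T>0$ and an integer $n\ge0$, and condition on the past up to time $n$.

Let $\tilde h$ equal $h_N$ before time $n$, and on $[n,n+T+1]$ let it solve
\[
\tilde h(t)=\frac KN\sum_j\Phi^{\tilde h}_{n,t}(e^{i\theta_j(n)};-i\omega_j).
\]
This is the field of the kinetic equation started from the empirical measure at time $n$. Let $\tilde\theta_j$ solve \eqref{one} in the field $\tilde h$, with frequency $\omega_j$, noise $W_j$ and $\tilde\theta_j(n)=\theta_j(n)$. Then $\zeta=N^{-1}\sum_je^{i\tilde\theta_j}-\tilde h/K$ is an average of conditionally independent centered processes. Gronwall's lemma gives
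\[
\sup|h_N-\tilde h|\le C_T\sup|\zeta|,
\]
where the suprema are over $[n,n+T+1]$.

Using a time grid of mesh $y\le1$, we bound the conditional expectation of $\sup|\zeta|$ by
\[
\frac{C_T}{y\sqrt N}+2\int\min(2,y|\omega|)\,g_N(d\omega)+C_T\,y^{1/3}.
\]
Letting $N\to\infty$ and then $y\to0$, we see that this expectation tends to zero, uniformly in $n$ and in the past. Changing one path changes $\sup|\zeta|$ by at most $2/N$. By McDiarmid's inequality, for fixed $\eta_1>0$ and large $N$, the conditional probability that $\sup|\zeta|>2\eta_1$ is at most $e^{-N\eta_1^2/2}$. For $\kappa<\eta_1^2/2$, the sum of these probabilities over $n\le e^{\kappa N}$ tends to zero.

By Lemma \ref{L-memory}, $|\tilde h-KF[\tilde h]|\le Ce^{-\alpha T}+C\eps_N$ on $[n+T,n+T+1]$. For $n=0$ the bound $C\eps_N$ holds on all of $[0,T+1]$, because $F[\tilde h](t)=\int\Phi^{\tilde h}_{0,t}\,d\mu_\inc$. In view of \eqref{duhamel}, the first claim follows by choosing $T$ large and then $\eta_1$ small. The second follows from $|F[h_N](t)|\le C\int_0^t|h_N|$ and Gronwall's lemma.
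\end{proof}

\subsection{Escape from incoherence}
We set
\[
T_N:=\frac{\log N}{2\lambda},\qquad t_\delta:=\inf\{t\ge0:\ |h_N(t)|\ge\delta\}.
\]

\begin{lemma}\label{L-exit}
For every $\eps\in(0,1)$, we have $\displaystyle\lim_{\delta\to0}\limsup_{N\to\infty}\bbp\big(|t_\delta-T_N|\ge\eps T_N\big)=0$.
\end{lemma}

\begin{proof}
Write $h=h_N$. Constants may depend on $\eps$, but not on $\delta$ or $N$. By It\^o's formula,
\[
Z_N(t)=\xi(t)+\frac1{2N}\sum_j\int_0^te^{(i\omega_j-D)(t-\tau)}\big(h(\tau)-\bar h(\tau)e^{2i\theta_j(\tau)}\big)\,d\tau,
\]
where
\[
\xi(t)=\frac1N\sum_j\Big(e^{(i\omega_j-D)t+i\theta_j(0)}+i\sqrt{2D}\int_0^te^{(i\omega_j-D)(t-\tau)+i\theta_j(\tau)}\,dW_j\Big).
\]
We have $\bbe|\xi(t)|^2=1/N$. In the same way, the equation
\[
de^{2i\theta_j}=\big((2i\omega_j-4D)e^{2i\theta_j}+he^{i\theta_j}-\bar he^{3i\theta_j}\big)dt+2i\sqrt{2D}\,e^{2i\theta_j}dW_j
\]
gives, for $\tau\le t_\delta$ and $y\ge0$,
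\[
\Big|\frac1N\sum_je^{i\omega_jy+2i\theta_j(\tau)}\Big|\le\frac\delta{2D}+|\xi_2(\tau,y)|,\qquad \bbe|\xi_2(\tau,y)|^2=\frac1N .
\]
Also $\bbe|N^{-1}\sum_je^{i\omega_jy}-\hat g(y)|^2\le1/N$. Hence on $[0,t_\delta]$
\begin{equation}\label{linear}
h-KA_0*h=K\xi+G,\qquad |G(t)|\le C\delta\int_0^te^{-D(t-\tau)}|h(\tau)|\,d\tau+\delta G_0(t),
\end{equation}
where $G_0\ge0$ is defined for all $t$ and $\bbe G_0(t)\le CN^{-1/2}$.

For $\gamma>0$ and $T\le t_\delta$, put
\[
\|u\|=\int_0^Te^{-\gamma t}|u|\,dt,\qquad Y_N=1+\sqrt N\int_0^\infty e^{-\gamma t}\big(|\xi|+G_0\big)\,dt .
\]
Then $\bbe Y_N\le C$ and $\|G\|\le C\delta\|h\|+\delta Y_NN^{-1/2}$. We apply \eqref{normal} to $u=h$, for which $X(0)=0$ and $|X|\le K$. If $\gamma>\lambda$, we solve for $X$ forward from $0$. If $\gamma<\lambda$ and $e^{-\gamma T}=N^{-1/2}$, we solve backward from $T$. In both cases $\|h\|\le C(N^{-1/2}+\|\xi\|+\|G\|)$. For small $\delta$, it follows that
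\begin{equation}\label{weighted}
\|h\|\le CY_NN^{-1/2},\qquad \|G\|\le C\delta Y_NN^{-1/2}.
\end{equation}

\emph{Early exit.} Take $\lambda<\gamma<\lambda/(1-\eps)$, and let $T=t_\delta$ on the event $t_\delta\le(1-\eps)T_N$. By Lemma \ref{L-error} and equicontinuity of $F[h]$, outside an event of vanishing probability we have $|h|\ge\delta/2$ on an interval of fixed length ending at $t_\delta$. Then $\|h\|\ge c_\delta e^{-\gamma(1-\eps)T_N}$ for some $c_\delta>0$. By \eqref{weighted}, $Y_N$ then exceeds a positive power of $N$, which has vanishing probability.

\emph{Late exit.} Take $\gamma=\lambda/(1+\eps)$ and $T=(1+\eps)T_N$, and work on the event $t_\delta\ge T$. Since $K\mathcal LA_0(\lambda)=1$,
\[
\int_0^Te^{-\lambda t}(h-KA_0*h)\,dt=K\int_0^Te^{-\lambda\tau}h(\tau)\int_{T-\tau}^\infty e^{-\lambda y}A_0(y)\,dy\,d\tau=O(e^{-\lambda T}),
\]
and $e^{-\lambda T}=o(N^{-1/2})$. With \eqref{linear} and \eqref{weighted}, this gives
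\begin{equation}\label{small}
\Big|\sqrt N\int_0^Te^{-\lambda t}\xi\,dt\Big|\le o(1)+C\delta Y_N .
\end{equation}

Let $\theta_j^0(t)=\theta_j(0)+\omega_jt+\sqrt{2D}\,W_j(t)$ be the uncoupled phases. Replacing $\theta_j$ by $\theta_j^0$ turns $\xi$ into $\xi^0=N^{-1}\sum_je^{i\theta_j^0}$. We have $|\theta_j-\theta_j^0|\le\int_0^t|h|$, which tends to zero in probability for fixed $t$. By It\^o's isometry, $N\bbe|\xi(t)-\xi^0(t)|^2$ is bounded by $4$ and tends to zero. The variables $\int_0^\infty e^{-\lambda t+i\theta_j^0(t)}dt$ are independent, identically distributed, bounded, rotation invariant and not almost surely zero. By the central limit theorem, $\sqrt N\int_0^Te^{-\lambda t}\xi\,dt$ converges in law to a nondegenerate complex Gaussian variable $\Xi$. Now \eqref{small} and Markov's inequality give
\[
\limsup_{N\to\infty}\bbp(t_\delta\ge T)\le\bbp\big(|\Xi|\le C\sqrt\delta\big)+C\sqrt\delta ,
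\]
and the right-hand side tends to zero with $\delta$.
\end{proof}

\subsection{Synchronization from random phases}

\begin{theorem}\label{T-part}
Suppose that $D>0$, that $g$ satisfies \eqref{mixture} and that $K>K_c$. Let the frequencies in \eqref{particle} be independent with law $g$. Let the initial phases be independent, uniform, and independent of the frequencies. Then for every $\eps\in(0,1)$ there is $\kappa>0$ such that, with probability tending to one as $N\to\infty$,
\begin{align*}
|Z_N(t)|&\le\eps&&\text{for all}\quad 0\le t\le(1-\eps)\frac{\log N}{2\lambda},\\
\big||Z_N(t)|-R_*\big|&\le\eps&&\text{for all}\quad (1+\eps)\frac{\log N}{2\lambda}\le t\le e^{\kappa N}.
\end{align*}
\end{theorem}

\begin{proof}
Put $\eps_1=\min(K\eps,\delta_0)$. Let $\eta,L$ be given by Lemma \ref{L-robust}(i) for $\eps_1$, and let $\kappa$ be given by Lemma \ref{L-error} for this $\eta$. For $0<\delta\le\eps_1$, let $\eta',L'$ be given by Lemma \ref{L-robust}(ii) for $\delta$, $\eps_1$ and $L$. With probability tending to one, $|h_N-KF[h_N]|$ is at most $\eta$ up to time $e^{\kappa N}$, and at most $\eta'$ up to time $N$.

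Suppose in addition that $|t_\delta-T_N|<\frac\eps2T_N$ and that $N$ is large. The first bound holds by the definition of $t_\delta$. By Lemma \ref{L-robust}(ii), $d_{h_N}<\eps_1$ on an interval of length $L$ that ends no later than $t_\delta+L'\le(1+\eps)T_N$. By Lemma \ref{L-robust}(i), this inequality persists until time $e^{\kappa N}$, which gives the second bound. Since $\kappa$ does not depend on $\delta$, we conclude by Lemma \ref{L-exit}, letting $N\to\infty$ and then $\delta\to0$.
\end{proof}

\end{document}
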